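\documentclass[11pt,oneside]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linktocpage=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\E}{\mathbb E}
\DeclareMathOperator{\PP}{\mathbb P}
\DeclareMathOperator{\Pf}{pf}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Li}{Li}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\sC}{\mathsf C}

\title[Occupation time and boundary current of the SSEP]{Exact large deviations for the occupation time and the boundary current of the symmetric exclusion process}
\author{Claude}
\date{Autonomous unpublished manuscript}

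\begin{document}

\begin{abstract}
We compute the large deviation rate function for the occupation time of a site in the one dimensional symmetric simple exclusion process, at every density. Landim proved the large deviation principle in 1992, with a rate function given by a variational problem. We also compute the large deviations of the current from a reservoir into the half line, for fast and for critically slow reservoirs. In the fast case this proves a formula predicted by macroscopic fluctuation theory, and determines the exact decay rate of the probability that a site is never occupied.

The proof starts from the half space six vertex model with two boundary parameters. In the symmetric limit, the generating function of its boundary height is a Pfaffian, which leads to a Fredholm determinant acting in the time variable. Negative dependence is then used to continue the asymptotics analytically and to cut the line into two half lines.
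\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Large deviations of the symmetric simple exclusion process (SSEP) have been understood in principle since Kipnis, Olla, and Varadhan \cite{KOV89} assigned a cost to each evolution of the density. To find the rate function of a particular observable, one must still solve a nonlinear variational problem in space and time. On the infinite lattice, answers are known for very few observables. The main examples are the current across a bond \cite{DG09} and the position of a tagged particle \cite{IMS21}, both obtained from exact formulas on the full line.

One of the oldest observables in the subject is the time for which a given site is occupied. For independent walks, its large deviations were computed by Cox and Griffeath \cite{CG84}. For the SSEP, Arratia \cite{A85} found the order of decay of the probability that a site stays empty, and Kipnis \cite{K87} proved a central limit theorem. Landim \cite{L92} proved a large deviation principle, whose speed in one dimension is $\sqrt t$. In two dimensions the rate function was found explicitly by Chang, Landim, and Lee \cite{CLL04}. In one dimension there are moderate deviation results \cite{GQ24} and partial results in the physics literature \cite{SM24}, but to our knowledge no formula for the rate function has been proved or conjectured.

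A related question concerns the half line in contact with a reservoir. Survival probabilities and low order cumulants of the current were studied in \cite{MVK14,SS23}. For a reservoir acting at a rate of order one, the full cumulant generating function was derived from macroscopic fluctuation theory by Grabsch, Moriya, Mallick, Sasamoto, and B\'enichou \cite{GMMSB24}, and by Sharma, Saha, Jangid, and Sadhu \cite{SSJS24}. These derivations are not rigorous. For rates of order $t^{-1/2}$, where the boundary condition is of Robin type, we know of no exact result beyond low order cumulants.

For asymmetric systems, half space models are by now much better understood, see for instance \cite{BBCW18,H23,DZ26}. In particular, He \cite{H23} showed that the half space six vertex model with \emph{two} boundary parameters is described by a Hall--Littlewood measure, and that the law of its height function at the boundary has a hidden free fermionic structure. He used this to prove Tracy--Widom asymptotics for the half space ASEP. Here we apply the symmetric limit of the same model to the two questions above.

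\subsection{Overview of results and proof}
We find the limiting cumulant generating functions of the occupation time on $\Z$ (Theorem \ref{thm: occ}) and of the current on the half line (Theorem \ref{thm: current}). The first is deduced from the second. The link is that an exponential weight on the occupation time acts like a reservoir of rate proportional to $t^{-1/2}$, so it is exactly the Robin regime which is needed.

As in \cite{H23}, we replace the particle system by the half space six vertex model and look for a Pfaffian. Both boundary parameters are used. One becomes the argument of a generating function, and the other becomes the rate of the reservoir. The Pfaffian formulas in \cite{H23} involve random shifts which diverge in the symmetric limit, so we cannot take a limit in them. Instead, we use interpolation to identify the generating function with a finite Pfaffian, quoting \cite{H23} for its symmetry in the rapidities. We then show that its square converges to a Fredholm determinant, whose kernel describes a random walk in the time interval $(0,t)$. A local limit theorem for this walk gives the asymptotics for small values of the argument. The theory of strongly Rayleigh measures \cite{BBL09} extends them to all values.

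These exact formulas do not apply to the occupation time on $\Z$. The last step is to show that deleting a bond at the origin changes its Laplace transform by a factor $e^{o(\sqrt t)}$. This is what reflection symmetry suggests in macroscopic fluctuation theory, and we give a direct microscopic proof.

\subsection{Occupation time}
In the SSEP $(\eta_s)$ on $\Z$, each site holds at most one particle, and each pair of neighbouring sites exchanges contents at rate $1$. We start from the product Bernoulli measure $\nu_\rho$, and let
\[
A_t=\frac1t\int_0^t\eta_s(0)\,ds,\qquad \chi=\rho(1-\rho).
\]

\begin{theorem}
\label{thm: occ}
Let $\rho\in(0,1)$. For every $\theta\in\R$, as $t\to\infty$, the quantity $t^{-1/2}\log\E e^{\theta\sqrt t A_t}$ converges to
\[
\Lambda_\rho(\theta)=\frac\theta2+\frac1\pi\int_0^1\!\!\int_0^\infty\log\left(1+\theta^2\,\frac{1-4\chi e^{-\sigma k^2}}{4k^2}\right)dk\,d\sigma-2I_{\theta(1-2\rho)>0}\int_0^1\kappa_\sigma\,d\sigma,
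\]
where $\kappa_\sigma$ is the unique solution in $(0,|\theta|/2)$ of
\[
(1-4\kappa^2/\theta^2)\,e^{-\sigma\kappa^2}=4\chi.
\]
Consequently, $A_t$ satisfies a large deviation principle with speed $\sqrt t$ and rate function $a\mapsto\sup_\theta(\theta a-\Lambda_\rho(\theta))$.
\end{theorem}

\begin{remark}
At $\rho=\frac12$ the last term is absent, and $\Lambda_{1/2}''(0)=1/(3\sqrt\pi)$. This agrees with the elementary asymptotics $\sqrt t\operatorname{Var}A_t\to4\chi/(3\sqrt\pi)$.
\end{remark}

\subsection{Half line SSEP}
Now let the particles move on $\{1,2,\dotsc\}$, again starting from $\nu_\rho$. If site $1$ is empty it is filled at rate $\Gamma\rho_0$, and if it is occupied it is emptied at rate $\Gamma(1-\rho_0)$. Let $Q_t$ be the number of particles which have entered by time $t$, minus the number which have left.

For $\omega>-1$, we write $\Omega=4\omega(1+\omega)$. For $\gamma\in(0,\infty]$, define
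\begin{equation}
\label{eq: mu}
\mu_\gamma(\omega)=\frac1{2\pi}\int_0^1\!\!\int_0^\infty\log\left(1+\frac{\Omega\, e^{-\sigma k^2}}{1+k^2/\gamma^2}\right)dk\,d\sigma-I_{\omega<-1/2}\int_0^1\kappa_\sigma\,d\sigma,
\end{equation}
where $\kappa_\sigma\in(0,\gamma)$ solves $(1-\kappa^2/\gamma^2)e^{-\sigma\kappa^2}=-\Omega$. When $\gamma=\infty$, the variable $\sigma$ can be scaled out, and
\begin{equation}
\label{eq: mu inf}
\mu_\infty(\omega)=-\frac{\Li_{3/2}(-\Omega)}{2\sqrt\pi}-2I_{\omega<-1/2}\sqrt{-\log(-\Omega)}.
\end{equation}

\begin{theorem}
\label{thm: current}
Let $\rho_0,\rho\in[0,1]$, and let $\Gamma=\Gamma(t)$ satisfy $\Gamma\sqrt t\to\gamma\in(0,\infty]$. Then for every $\lambda\in\R$,
\[
\lim_{t\to\infty}\frac1{\sqrt t}\log\E e^{\lambda Q_t}=\mu_\gamma(\omega_\lambda),\qquad 1+\omega_\lambda=(1-\rho_0+\rho_0e^\lambda)(1-\rho+\rho e^{-\lambda}).
\]
Consequently, $Q_t/\sqrt t$ satisfies a large deviation principle with speed $\sqrt t$ and rate function $a\mapsto\sup_\lambda(\lambda a-\mu_\gamma(\omega_\lambda))$.
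\end{theorem}

A fixed rate $\Gamma$ gives $\gamma=\infty$, which is the case predicted in \cite{GMMSB24,SSJS24}. It also yields the constant in Arratia's problem.

\begin{corollary}
\label{cor: persist}
For the SSEP on $\Z$ started from $\nu_\rho$, with $\rho\in(0,1)$,
\[
\lim_{t\to\infty}\frac1{\sqrt t}\log\PP(\eta_s(0)=0\text{ for all }s\le t)=-\frac{\Li_{3/2}(4\chi)}{\sqrt\pi}-4I_{\rho>1/2}\sqrt{-\log(4\chi)}.
\]
\end{corollary}

\begin{remark}
The indicator in \eqref{eq: mu} does not signal a phase transition, since $\mu_\gamma$ is analytic on $(-1,\infty)$ by Lemma \ref{lem: continuation}. All our results use Bernoulli initial data in an essential way, and we do not treat general deterministic initial data.
\end{remark}

\subsection{An exact formula}
Let $N_t$ be the number of particles in the half line SSEP with $\rho_0=1$ and $\rho=0$, and let
\[
Z_t(\omega)=\E(1+\omega)^{N_t}.
\]
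This is an entire function, because $N_t$ is bounded by a Poisson variable. All the results above come from the following formula for it. Define
\[
(M_af)(s)=\int_0^sae^{-a(s-r)}f(r)\,dr,\qquad J=\frac{1+M_1}2,\qquad \pi_k(s)=\frac{e^{-s}s^k}{k!},
\]
and let $K$ be the operator on $(0,t)$ with kernel
\[
K(s,r)=\sum_{k\ge0}(M_\Gamma J\pi_k)(s)\,(M_\Gamma\pi_k)(r).
\]
We also need two functions and two linear functionals,
\begin{align*}
f_1&=\tfrac12+\omega M_\Gamma1,&\ell_1(f)&=f(t)-f(0),\\
f_2&=\omega-\tfrac12\Omega M_\Gamma M_11,&\ell_2(f)&=\int_0^t\Gamma e^{-\Gamma r}f(r)\,dr.
\end{align*}

\begin{theorem}
\label{thm: fredholm}
For all $t,\Gamma>0$ and $\omega\in\C$, with $\Omega=4\omega(1+\omega)$,
\[
Z_t(\omega)^2=\det\left(1+\Omega K+f_1\otimes\ell_1+f_2\otimes\ell_2\right)_{H^1(0,t)}.
\]
\end{theorem}

\subsection{Outline}
Section \ref{sec: 6vm} reduces the half line problems to $Z_t$ and proves a Pfaffian formula for its six vertex analogue. Section \ref{sec: fredholm} proves Theorem \ref{thm: fredholm}. Section \ref{sec: prelim} prepares the analytic continuation. Theorem \ref{thm: current} and Corollary \ref{cor: persist} are proved in Section \ref{sec: half}, and Theorem \ref{thm: occ} in Section \ref{sec: occ}.

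\subsection{Notation}
We write $I_S$ for the indicator of a statement $S$, and $f\otimes\ell$ for the operator $g\mapsto\ell(g)f$. The Sobolev space $H^1(0,t)$ is used only to make $\ell_1$ bounded. For functions on a set of sites, $h\cdot\eta=\sum_xh(x)\eta(x)$. The value of a constant $C$ may differ between occurrences.

\section{The half space six vertex model in the symmetric limit}
\label{sec: 6vm}
This section explains why $Z_t$ is the only function we need on the half line, and then computes a discrete version of it.

\subsection{Reduction to one parameter}
The dependence on the single combination $\omega_\lambda$ is familiar from \cite{DDR04,DG09}.

\begin{lemma}
\label{lem: reduction}
We have $\E e^{\lambda Q_t}=Z_t(\omega_\lambda)$. Also, for the SSEP on $\{1,2,\dotsc\}$ with no reservoir, started from $\nu_\rho$,
\begin{equation}
\label{eq: killing}
\E\exp\left(-\Gamma\int_0^t\eta_s(1)\,ds\right)=Z_t(-\rho).
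\end{equation}
\end{lemma}
\begin{proof}
Place a token on each site, and exchange the tokens across each bond at rate $1$. At rate $\Gamma$, mark the token at site $1$. The number of marked tokens at time $t$ has the law of $N_t$.

Give the tokens independent Bernoulli$(\rho)$ values. Each time a token is marked, including when it was marked before, replace its value by a fresh Bernoulli$(\rho_0)$ variable. The values then perform the SSEP with a reservoir, and $Q_t$ is the sum over marked tokens of the final value minus the initial value. Conditioning on the clocks gives the first claim.

If the values are never replaced, they perform the SSEP with no reservoir. Both sides of \eqref{eq: killing} are then the probability that every marked token has value $0$.
\end{proof}

\subsection{The six vertex model}
We describe the model of \cite{H23} in terms of particles, which correspond to the absence of arrows there. It has rapidities $a_1,\dotsc,a_n\in(0,1)$, a bulk parameter $q\in[0,1)$, and boundary parameters $\mathsf t\in[0,1)$ and $\nu>0$ with $\nu\mathsf t<1$. Let
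\[
\mathbf p_{ij}=\frac{1-a_ia_j}{1-qa_ia_j}\quad(i<j),\qquad \mathbf p_{jj}=\frac{1-a_j^2}{(1-\nu\mathsf ta_j)(1+a_j/\nu)}.
\]
The sites $1,\dotsc,n$ start empty, and we perform $n$ sweeps. Sweep $j$ visits the bonds $\{j-i,j-i+1\}$ for $i=1,\dotsc,j-1$, in this order. If the bond holds exactly one particle, the particle crosses it with probability $\mathbf p_{ij}$ from the left and $q\mathbf p_{ij}$ from the right. At the end of the sweep, site $1$ is filled with probability $\mathbf p_{jj}$ if it is empty, and emptied with probability $\mathsf t\mathbf p_{jj}$ if it is occupied. The height function $h(n,n)$ is the number of empty sites after the last sweep.

\begin{theorem}[{\cite[Theorem 1.6]{H23}}]
\label{thm: He}
The variable $h(n,n)$ is distributed as the length of a partition $\lambda$ under the (possibly signed) measure proportional to $h_\lambda(q,\mathsf t,\nu)P_\lambda(a_1,\dotsc,a_n;q)$. Here $P_\lambda$ is the Hall--Littlewood polynomial, and $h_\lambda$ is an explicit product of Rogers--Szeg\H o polynomials which does not depend on the $a_i$. In particular, each $\PP(h(n,n)=k)$ is a symmetric rational function of $a_1,\dotsc,a_n$.
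\end{theorem}

We now define the symmetric version. Let $b=1/\Gamma$, let $x_1,\dotsc,x_n\in(0,b)$, and put
\[
r(x)=\frac x{1+x},\qquad p(x)=\frac{2x}{x+b}.
\]
Start with $n$ unmarked tokens. In sweep $j$, exchange the tokens across $\{j-i,j-i+1\}$ with probability $r(x_i+x_j)$, for $i=1,\dotsc,j-1$. Then mark the token at site $1$ with probability $p(x_j)$. Let $N^{(n)}$ be the final number of marked tokens, and let
\[
W_n(x_1,\dotsc,x_n)=\E(1+\omega)^{N^{(n)}},\qquad W_0=1.
\]
We regard $W_n$ as a polynomial in $\omega$ and a rational function of the $x_i$.

\begin{lemma}
\label{lem: properties}
Let $D_n=\prod_i(x_i+b)\prod_{i<j}(1+x_i+x_j)$. Then:
\begin{enumerate}
\item $D_nW_n$ is a symmetric polynomial of degree at most $n$ in each $x_i$.
\item $W_n|_{x_n=-x_{n-1}}=W_{n-2}$.
\item $W_n|_{x_n=\infty}=(1+2\omega)W_n|_{x_n=0}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each $x_i$ enters $n$ steps, whose weights have numerators of degree at most one. This gives polynomiality and the degree bound. For the symmetry, fix $\rho\in(\frac12,1)$ and take
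\[
a_i=q^{x_i},\qquad \mathsf t=\frac{1-\rho}\rho,\qquad \nu\mathsf t=q^b,\qquad q\uparrow1.
\]
Then $\mathbf p_{ij}\to r(x_i+x_j)$, $\mathbf p_{jj}\to\rho p(x_j)$, and $\mathsf t\mathbf p_{jj}\to(1-\rho)p(x_j)$. In the limit, the boundary step replaces the content of site $1$ by a fresh Bernoulli$(\rho)$ variable with probability $p(x_j)$. As in Lemma \ref{lem: reduction}, $\PP(h(n,n)=n)$ therefore converges to the value of $W_n$ at $\omega=-\rho$. By Theorem \ref{thm: He}, $W_n$ is symmetric for these $\omega$, and hence for all $\omega$.

For (2), the marking step acts by the matrix $1-p(x)+p(x)P$, where $P$ is idempotent. Its eigenvalues are $1$ and $(b-x)/(b+x)$, so the steps with parameters $x$ and $-x$ are inverse to each other. If $x_n=-x_{n-1}$, then the exchange across $\{1,2\}$ in sweep $n$ has weight $r(0)=0$. The other exchanges in that sweep commute with marking, so the last two marking steps cancel. What remains of the last two sweeps consists of exchanges, which preserve the number of marks.

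For (3), $p(0)=0$ gives $W_n|_{x_n=0}=W_{n-1}$. At $x_n=\infty$, every exchange in sweep $n$ takes place, which carries the unmarked token at site $n$ to site $1$. Since $p(\infty)=2$, the last step contributes a factor $1+2\omega$.
\end{proof}

\subsection{A Pfaffian formula}
For $n=2$, write $p_1=p(x)$ and $p_2=p(y)$. Conditioning on the only exchange gives
\begin{equation}
\label{eq: W2}
\begin{split}
W_2(x,y)&=1+\omega(p_1+p_2-p_1p_2)+\omega(1+\omega)r(x+y)p_1p_2\\
&=1+\frac{x+y}{(x+b)(y+b)}\left(2b\omega+\frac{\Omega\, xy}{1+x+y}\right).
\end{split}
\end{equation}
Let $B_0(x,y)=\frac{x-y}{x+y}$ and $B=B_0W_2$. Recall Schur's identity, which says that $\Pf(B_0(x_i,x_j))=\prod_{i<j}B_0(x_i,x_j)$ for even $n$.

The next result is a rational version of the Pfaffian evaluations of triangular partition functions in \cite{BFK23,GGMW23}, which extend work of Kuperberg \cite{K02}. We include a proof, by the usual interpolation method.

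\begin{proposition}
\label{prop: pfaffian}
For even $n$,
\[
W_n(x_1,\dotsc,x_n)=\frac{\Pf(B(x_i,x_j))_{i,j=1}^n}{\Pf(B_0(x_i,x_j))_{i,j=1}^n}.
\]
\end{proposition}
\begin{proof}
Call the right hand side $Y_n$. We first check that it has the three properties in Lemma \ref{lem: properties}.

The product $D_n\prod_{i<j}(x_i+x_j)\Pf(B(x_i,x_j))$ is an antisymmetric polynomial, so $D_nY_n$ is a symmetric polynomial. By (3) for $W_2$, we have $B(x,\infty)=-(1+2\omega)B(x,0)$. Also $B_0(x,\infty)=-B_0(x,0)$. This gives (3) for $Y_n$. In particular $Y_n$ is finite at $x_n=\infty$, which gives the degree bound. As $x_n\to-x_{n-1}$, the only singular entry in either Pfaffian is the one indexed by $(n-1,n)$. Since $W_2(x,-x)=1$, we obtain (2).

Now suppose that $W_{n-2}=Y_{n-2}$. By (1) and (2),
\[
D_n(W_n-Y_n)=E\prod_{i<j}(x_i+x_j),
\]
where $E$ is a symmetric polynomial of degree at most one in each variable. Write $E=E_0+x_nE_1$. Property (3) becomes
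\[
bE_1\prod_{j<n}(1+x_j)=(1+2\omega)E_0\prod_{j<n}x_j.
\]
We may assume that $\omega\ne-\frac12$, since both $W_n$ and $Y_n$ are polynomials in $\omega$. Then $E_0=c\prod_{j<n}(1+x_j)$ and $E_1=cb^{-1}(1+2\omega)\prod_{j<n}x_j$ for some constant $c$. The monomials $x_1$ and $x_n$ have coefficients $c$ and $0$ in $E$. By symmetry $c=0$, so $E=0$.
\end{proof}

\section{A Fredholm determinant formula}
\label{sec: fredholm}
We now pass to continuous time. In spirit this is similar to St\'ephan's Hamiltonian limit of the Izergin determinant \cite{S17}. Fix $t$ and $\Gamma$. For large even $n$, choose distinct numbers $x_i=\frac t{2n}(1+O(n^{-1}))$, and let $u_i=1/x_i$.

\begin{lemma}
\label{lem: limit}
As $n\to\infty$, $W_n\to Z_t(\omega)$ locally uniformly in $\omega\in\C$.
\end{lemma}
\begin{proof}
Before sweep $j$, the marked sites lie in $\{1,\dotsc,j-1\}$, so the sweep visits every bond which touches a marked site. We have $r(x_i+x_j)=t/n+O(n^{-2})$ and $p(x_j)=\Gamma t/n+O(n^{-2})$. Hence, from any fixed set of marked sites, the transition probabilities of a sweep are those of $1+(t/n)\mathcal Q$ up to a total error $O(n^{-2})$, uniformly in $j$. Here $\mathcal Q$ is the generator of the marked set in Lemma \ref{lem: reduction}. That chain has countable state space and does not explode, so $N^{(n)}\to N_t$ in law. Finally, $N^{(n)}$ is at most the number of successful marking steps, whose exponential moments are bounded in $n$.
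\end{proof}

\subsection{Cauchy matrices}
For functions on $(0,\infty)$, let $\widehat f(u)=\int_0^\infty e^{-us}f(s)\,ds$ and $\|f\|_*^2=\int_0^\infty e^{-2s}|f(s)|^2\,ds$. Let $\sC$ be the matrix with entries $1/(u_i+u_j)$, and define the bilinear form
\[
\langle f,g\rangle_n=\sum_{i,j}\widehat f(u_i)(\sC^{-1})_{ij}\widehat g(u_j).
\]

\begin{lemma}
\label{lem: projection}
If $\|f\|_*$ and $\|g\|_*$ are finite, then $\langle f,g\rangle_n\to\int_0^tfg$. Moreover, $|\langle f,g\rangle_n|\le C\|f\|_*\|g\|_*$ for large $n$, with $C$ depending only on $t$.
\end{lemma}
\begin{proof}
It suffices to treat real functions. Let $\Theta(z)=\prod_i\frac{u_i-z}{u_i+z}$, which converges to $e^{-tz}$. Since $\sC$ is the Gram matrix of the functions $e^{-u_is}$ in $L^2(0,\infty)$,
\[
\langle f,f\rangle_n=\max_\varphi\frac{(\int f\varphi)^2}{\|\varphi\|_2^2}\le\|f\|_*^2\max_\varphi\frac{\|e^s\varphi\|_2^2}{\|\varphi\|_2^2},
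\]
where $\varphi$ ranges over the nonzero elements of their span. The rational function $\widehat\varphi/\Theta$ vanishes at infinity and has poles only at the $u_i$. It lies in the Hardy space of the left half plane, so its $L^2$ norm on $\Re z=-1$ is at most its $L^2$ norm on $\Re z=0$. We have $|\Theta|\le\Theta(-1)$ on the first line and $|\Theta|=1$ on the second. By Plancherel's theorem, $\|e^s\varphi\|_2\le\Theta(-1)\|\varphi\|_2$, which proves the bound.

If $f=e^{-as}$ and $g=e^{-a's}$ with $a,a'>0$, then bordering $\sC$ by one row and column and using Cauchy's determinant gives
\[
\langle f,g\rangle_n=\frac{1-\Theta(a)\Theta(a')}{a+a'}\longrightarrow\int_0^te^{-(a+a')s}\,ds.
\]
These exponentials span a dense subspace for $\|\cdot\|_*$, so the convergence follows.
\end{proof}

Let $\mathbf e=(1,\dotsc,1)^T$ and $\mathbf x=(x_1,\dotsc,x_n)^T$. We also write $\widehat f$ for the column vector with entries $\widehat f(u_i)$, so that $\mathbf x=\widehat1$.

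\begin{lemma}
\label{lem: boundary}
We have $\mathbf e^T\sC^{-1}\mathbf x=0$. If $f$ is smooth on $[0,\infty)$ with $\|f\|_*+\|f'\|_*<\infty$, then $-\mathbf e^T\sC^{-1}\widehat f=\langle1,f'\rangle_n$.
\end{lemma}
\begin{proof}
Let $U=\operatorname{diag}(u_i)$ and $\vartheta=\mathbf e^T\sC^{-1}\mathbf x$. Multiplying $U\sC+\sC U=\mathbf e\mathbf e^T$ by $\mathbf x^T\sC^{-1}$ on the left and $\sC^{-1}$ on the right gives
\begin{equation}
\label{eq: lyapunov}
\mathbf x^T\sC^{-1}U+\mathbf e^T\sC^{-1}=\vartheta\,\mathbf e^T\sC^{-1}.
\end{equation}
Applying this to $\mathbf x$ gives $2\vartheta=\vartheta^2$. The matrix $\sC-\frac12\mathbf x\mathbf e^T$ has determinant $(1-\vartheta/2)\det\sC$ and entries $-\frac12x_iB_0(x_i,x_j)$. It is invertible by Schur's identity, so $\vartheta=0$. The second claim follows from \eqref{eq: lyapunov} and $U\widehat f=\widehat{f'}+f(0)\mathbf e$.
\end{proof}

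\subsection{Proof of Theorem \ref{thm: fredholm}}
Put $u=1/x$, $v=1/y$, $m(u)=\frac1{1+bu}$, and $e(u)=\frac1{1+u}$. The operators $M_\Gamma$ and $M_1$ multiply Laplace transforms by $m$ and $e$. By \eqref{eq: W2},
\[
-\frac x2B(x,y)=\frac{u-v}{2u}\left(\frac1{u+v}+m(u)m(v)\left(2b\omega+\frac\Omega{uv+u+v}\right)\right).
\]
We use the identities
\[
\frac{u-v}{2u(u+v)}=\frac1{u+v}-\frac1{2u},\qquad b(u-v)m(u)m(v)=m(v)-m(u),
\]
\[
\frac{u-v}{2u(uv+u+v)}=\frac{1+e(u)}2\sum_{k\ge0}e(u)^{k+1}e(v)^{k+1}-\frac{e(u)}{2u}.
\]
Let $g_2(s)=\Gamma e^{-\Gamma s}$, and for $k\ge0$ let $f_{k+3}=\Omega M_\Gamma J\pi_k$ and $g_{k+3}=M_\Gamma\pi_k$. Since $\widehat\pi_k=e(u)^{k+1}$, the identities give
\[
\left(-\frac{x_i}2B(x_i,x_j)\right)_{i,j=1}^n=\sC-\widehat f_1\mathbf e^T+\sum_{k\ge2}\widehat f_k\,\widehat g_k^{\,T}.
\]
The same matrix with $B_0$ in place of $B$ has determinant $\det\sC$, by the proof of Lemma \ref{lem: boundary}. Proposition \ref{prop: pfaffian}, Lemma \ref{lem: boundary}, and the identity $\det(1+XY)=\det(1+YX)$ now give
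\[
W_n^2=\det\left(\delta_{ij}+\ell_i^{(n)}(f_j)\right)_{i,j\ge1},
\]
where $\ell_1^{(n)}(f)=\langle1,f'\rangle_n$ and $\ell_i^{(n)}(f)=\langle g_i,f\rangle_n$ for $i\ge2$.

We have $\|\pi_k\|_*^2=\binom{2k}k4^{-2k-1}\le4^{-k}$. The operators $M_a$ are contractions for $\|\cdot\|_*$, and $(M_af)'=a(f-M_af)$. By Lemma \ref{lem: projection}, it follows that $|\ell_i^{(n)}(f_j)|\le C2^{-i-j}$ uniformly in $n$. The same lemma gives $\ell_i^{(n)}(f_j)\to\ell_i(f_j)$, where $\ell_i(f)=\int_0^tg_if$ for $i\ge2$. Thus the infinite matrices converge in trace norm, and Lemma \ref{lem: limit} gives $Z_t(\omega)^2=\det(\delta_{ij}+\ell_i(f_j))$.

This is the Fredholm determinant of $1+\sum_if_i\otimes\ell_i$, where the sum converges in trace norm on $H^1(0,t)$. The terms with $i\ge3$ add up to $\Omega K$. \qed

\section{Asymptotics: Preliminaries}
\label{sec: prelim}
Theorem \ref{thm: fredholm} will give asymptotics for small $\omega$. Here we collect what is needed to reach all $\omega>-1$.

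\subsection{Strongly Rayleigh measures}
A probability measure on $\{0,1\}^n$ is \emph{strongly Rayleigh} if its generating polynomial does not vanish when all variables lie in the open upper half plane. We use the following facts, due to Borcea, Br\"and\'en, and Liggett.

\begin{theorem}[{\cite[Sections 2--4, in particular Theorem 4.20]{BBL09}}]
\label{thm: SR}
Product measures are strongly Rayleigh. The class is closed under independent products, marginals, limits, and reweighting by $e^{h\cdot\eta}$. It is also closed under exchanging two given coordinates with a given probability. Under a strongly Rayleigh measure, distinct coordinates have nonpositive covariance, and the number of particles is distributed as a sum of independent Bernoulli variables.
\end{theorem}

The last property was applied to currents by Liggett \cite{L09}. For us it gives a normal family on $\mathcal D=\C\setminus(-\infty,-1]$.

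\begin{lemma}
\label{lem: normal}
The function $\log Z_t$ extends analytically from $(-1,\infty)$ to $\mathcal D$. On each compact subset of $\mathcal D$ we have $|\log Z_t|\le C\E N_t$, where $C$ depends only on that subset.
\end{lemma}
\begin{proof}
A marking step can be performed by adding a marked site, exchanging it with site $1$ with probability $p(x_j)$, and deleting it. By Theorem \ref{thm: SR}, the marked set in the discrete model is strongly Rayleigh. Hence $W_n=\prod_i(1+p_i\omega)$ for some $p_i\in[0,1]$ with $\sum_ip_i=\E N^{(n)}$. On a compact subset of $\mathcal D$, we have $|\log(1+p\omega)|\le Cp$ for all $p\in[0,1]$. The claim follows from Lemma \ref{lem: limit} and Vitali's theorem.
\end{proof}

\subsection{Analytic continuation}
\begin{lemma}
\label{lem: continuation}
For each $\gamma\in(0,\infty]$, the function $\mu_\gamma$ is real analytic on $(-1,\infty)$.
\end{lemma}
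\begin{proof}
Suppose first that $\gamma<\infty$. All estimates below are then uniform in $\sigma\in[0,1]$. Away from $\omega=-\frac12$ we have $\Omega>-1$, so the double integral in \eqref{eq: mu} is analytic. For $\omega<-\frac12$, $\kappa_\sigma$ is analytic by the implicit function theorem. It remains to consider $\omega$ near $-\frac12$.

Let $\zeta=1+2\omega$, so that $\Omega=\zeta^2-1$, and let $F(k)=(1+k^2/\gamma^2)e^{\sigma k^2}-1$. For $\zeta>0$, the inner integral in \eqref{eq: mu}, with its prefactor, is
\[
H(\zeta)=\frac1{4\pi}\int_\R\log\frac{F(k)+\zeta^2}{F(k)+1}\,dk,\qquad\text{and}\qquad H'(\zeta)=\frac1{2\pi}\int_\R\frac{\zeta\,dk}{F(k)+\zeta^2}.
\]
The function $F$ is even, has a double zero at $0$, and is positive elsewhere on $\R$. By compactness and its growth, there is a $\delta>0$ such that $|F(k)|\ge\delta|k|^2$ in the strip $|\Im k|\le\delta$. For small $\zeta$, the function $F+\zeta^2$ therefore has exactly two zeros $\pm i\kappa(\zeta)$ in this strip. Here $\kappa$ is odd and analytic, and for $\zeta>0$ it is the positive solution of $(1-\kappa^2/\gamma^2)e^{-\sigma\kappa^2}=-\Omega$.

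Move the contour to $\Im k=\delta$. Differentiating $F(i\kappa)=-\zeta^2$ shows that the residue contributes $i\zeta/F'(i\kappa)=\kappa'(\zeta)/2$. The remaining integral is odd and analytic near $\zeta=0$. Thus $H-\kappa/2$ extends to an even analytic function, and the continuation of $H$ satisfies $H(-\zeta)=H(\zeta)-\kappa(\zeta)$. Its value at $0$ is given by the original integral, by monotone convergence. Integrating in $\sigma$ gives exactly \eqref{eq: mu}.

If $\gamma=\infty$, then $H$ and $\kappa$ are $\sigma^{-1/2}$ times their values at $\sigma=1$, and we apply the same argument at $\sigma=1$.
\end{proof}

\section{Asymptotics: The half line}
\label{sec: half}
Throughout this section, $t\to\infty$ and $\Gamma\sqrt t\to\gamma\in(0,\infty]$. We first find the traces of powers of $K$, and then deduce the asymptotics of $Z_t$.

\subsection{Traces}
Let
\[
G(s,r)=\sum_{k\ge0}\pi_k(s)\pi_k(r)=e^{-s-r}\mathrm I_0(2\sqrt{sr}),
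\]
where $\mathrm I_0$ is the modified Bessel function. On $L^2(0,t)$ we have $K=M_\Gamma JGM_\Gamma^*$. Each factor is a step of a Markov chain which is killed on leaving $(0,t)$:
\begin{itemize}
\item $M_\Gamma$ subtracts, and $M_\Gamma^*$ adds, an exponential variable of rate $\Gamma$.
\item $J$ subtracts an exponential variable of rate $1$, with probability $\frac12$.
\item $G$ jumps from $s$ according to the probability density $G(s,\cdot)$.
\end{itemize}
In particular, $K$ is a contraction for the supremum norm. The traces of $K^m$ on $H^1(0,t)$ and $L^2(0,t)$ agree, since both are computed from the same series of rank one operators.

\begin{lemma}
\label{lem: traces}
We have $0\le\tr K^m\le C\sqrt t$, with $C$ independent of $m\ge1$, $t$, and $\Gamma$. For each $m$,
\[
\frac{\tr K^m}{\sqrt t}\to\frac1\pi\int_0^1\!\!\int_0^\infty\left(\frac{e^{-\sigma k^2}}{1+k^2/\gamma^2}\right)^mdk\,d\sigma.
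\]
\end{lemma}
\begin{proof}
By cyclicity, $\tr K^m=\tr(M_\Gamma^*M_\Gamma JG)^m$. Run the chain from $s$ through the first $4m-1$ factors, and let $X$ be its final position. Then
\begin{equation}
\label{eq: trace}
\frac{\tr K^m}{\sqrt t}=\int_0^1\E_{s=\sigma t}\left[\sqrt t\,G(X,\sigma t)\,I_{\text{not killed}}\right]d\sigma.
\end{equation}
Since $\sum_k\pi_k(r)=1$, we have $G(r,s)\le\max_k\pi_k(s)\le Cs^{-1/2}$. So the quantity in brackets is at most $C\sigma^{-1/2}$. This proves the bound, and allows us to take the limit for fixed $\sigma\in(0,1)$.

From $\mathrm I_0(z)\sim e^z/\sqrt{2\pi z}$, we get
\[
\sqrt t\,G(\sigma t+y\sqrt t,\sigma t+y'\sqrt t)\to\frac{e^{-(y-y')^2/4\sigma}}{\sqrt{4\pi\sigma}},
\]
locally uniformly in $y$ and $y'$. Hence the steps of the chain, divided by $\sqrt t$, converge jointly to independent variables, and the probability of being killed tends to $0$. In the limit, a $G$ step has characteristic function $e^{-\sigma k^2}$, a pair $M_\Gamma^*M_\Gamma$ has characteristic function $(1+k^2/\gamma^2)^{-1}$, and a $J$ step vanishes. The expectation in \eqref{eq: trace} converges to the density at $0$ of the sum of all $4m$ limiting steps. Fourier inversion finishes the proof.
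\end{proof}

\subsection{The generating function}
\begin{proposition}
\label{prop: Z}
For every $\omega>-1$, we have $t^{-1/2}\log Z_t(\omega)\to\mu_\gamma(\omega)$.
\end{proposition}
\begin{proof}
Let $\omega$ be a small complex number. Then $1+\Omega K$ is invertible, and Theorem \ref{thm: fredholm} gives
\[
Z_t(\omega)^2=\det(1+\Omega K)\det\left(\delta_{ij}+\ell_i\left((1+\Omega K)^{-1}f_j\right)\right)_{i,j=1}^2.
\]
In the supremum norm, uniformly in $t$ and $\Gamma$, we have $(1+\Omega K)^{-1}=1+O(|\omega|)$, $f_1=\frac12+O(|\omega|)$, and $f_2=O(|\omega|)$. The functionals $\ell_1$ and $\ell_2$ have norm at most $2$, and $\ell_1$ vanishes on constants. So the $2\times2$ determinant is $1+O(|\omega|)$. On a fixed disc around $0$, we therefore have
\[
\log Z_t(\omega)=\frac12\sum_{m\ge1}\frac{(-1)^{m-1}}m\Omega^m\tr K^m+O(1).
\]
By Lemma \ref{lem: traces}, $t^{-1/2}\log Z_t$ converges uniformly on this disc, and its limit at real points is $\mu_\gamma$.

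In particular, $\E N_t=(\log Z_t)'(0)=O(\sqrt t)$. By Lemma \ref{lem: normal} and Vitali's theorem, $t^{-1/2}\log Z_t$ converges on all of $\mathcal D$ to an analytic function. By Lemma \ref{lem: continuation}, this function equals $\mu_\gamma$ on $(-1,\infty)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: current}]
Since $\omega_\lambda>-1$, the limit follows from Lemma \ref{lem: reduction} and Proposition \ref{prop: Z}. It is finite and differentiable for all $\lambda\in\R$, so the G\"artner--Ellis theorem \cite[Theorem 2.3.6]{DZ98} gives the large deviation principle.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: persist}]
The origin stays empty exactly when it starts empty and each ring of a bond $\{0,\pm1\}$ finds the corresponding site $\pm1$ empty. Until this fails, the two half lines evolve independently with no reservoir. By \eqref{eq: killing}, the probability is $(1-\rho)Z_t(-\rho)^2$ with $\Gamma=1$. Now apply Proposition \ref{prop: Z} and \eqref{eq: mu inf}.
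\end{proof}

\section{Asymptotics: Occupation time}
\label{sec: occ}
It remains to compare the line with two independent half lines. Fix $\rho\in(0,1)$ and $\gamma\in(0,\infty)$, and let
\[
\Gamma=\gamma/\sqrt t,\qquad V(x)=\Gamma I_{x\in\{0,1\}}.
\]
We work on the segment $\{1-L,\dotsc,L\}$ with $L\ge t$, which is preserved by the reflection $x\mapsto1-x$. All estimates will be uniform in $L$. We call $\{0,1\}$ the \emph{central} bond and all other bonds \emph{ordinary}.

For $c\in\{0,1\}$, consider the SSEP in which the central bond has rate $c$ and the ordinary bonds have rate $1$. Write $c_e$ for the rate of a bond $e$, and define
\[
R_s^c(\eta)=\E_\eta\exp\left(-\int_0^sV\cdot\eta_r\,dr\right),\qquad P_c=\sum_\eta\nu_\rho(\eta)R_t^c(\eta).
\]

\begin{proposition}
\label{prop: cut}
As $t\to\infty$, $\log P_1-\log P_0=o(\sqrt t)$, uniformly in $L\ge t$.
\end{proposition}

\subsection{A gradient estimate}
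Let $X$ and $Y$ be independent random walks with jump rates $c_e$, started from $x$ and $y$, and let $\tau$ be their meeting time. Define
\[
\psi_s^c(x,y)=\E\exp\left(\int_0^{s\wedge\tau}V(Y_r)\,dr\right).
\]
If $\Delta$ is the generator of one walk, then $\partial_s\psi=(\Delta_x+\Delta_y+V(y))\psi$ off the diagonal. Also $\psi=1$ on the diagonal and at $s=0$.

\begin{lemma}
\label{lem: walks}
We have $\E\exp(2\int_0^tV(Y_r)\,dr)\le C$. There is an $\varepsilon_t\to0$ such that $\psi_s^c(x,y)\le1+\varepsilon_t$ whenever $s\le t$ and $\{x,y\}$ is an ordinary bond.
\end{lemma}
\begin{proof}
For $r\le t$, the transition probabilities of $Y$ are at most $Cr^{-1/2}$. So there is a $\delta=\delta(\gamma)>0$ such that $\E\int_0^{\delta t}2V(Y_r)\,dr\le\frac12$ from every starting point. Khasminskii's lemma and the Markov property bound the exponential moment by $2^{\lceil1/\delta\rceil}$.

Let $\{x,y\}$ be an ordinary bond. Before time $\tau$, the distance between the walks decreases at rate $2$ and increases at rate at most $2$. Hence $\PP(\tau>T)\le CT^{-1/2}$. By Cauchy--Schwarz, $\psi_s^c(x,y)\le e^{\Gamma T}+CT^{-1/4}$. Now take $T=t^{1/4}$.
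\end{proof}

The next argument is a discrete form of the doubling of variables used for gradient bounds in \cite{IL90}.

\begin{lemma}
\label{lem: gradient}
Suppose that $\eta'$ is obtained from $\eta$ by moving a particle from $x$ to an empty site $y$. Then $R_s^c(\eta)\le\psi_s^c(x,y)R_s^c(\eta')$.
\end{lemma}
\begin{proof}
Regard $z=R_s^c(\eta)/R_s^c(\eta')$ as a function of the pair $(\eta,\eta')$. A superscript $e$ will denote exchange across the bond $e$, applied to both configurations. This gives another pair of the same type. With $\alpha_e=R_s^c(\eta'^e)/R_s^c(\eta')>0$, the Feynman--Kac equation gives
\[
\partial_sz=\sum_ec_e\alpha_e(z^e-z)+(V(y)-V(x))z.
\]
If $e$ contains exactly one of $x$ and $y$, then the exchange fixes one of $\eta$ and $\eta'$. So $\alpha_e$ is $1$ or $z/z^e$, and in both cases $\alpha_e(z^e-z)\le z^e-z$. If $e=\{x,y\}$, then $\alpha_e(z^e-z)=1-z^2\le2(1-z)$. Therefore
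\[
\partial_sz\le\sum_{e\cap\{x,y\}=\emptyset}c_e\alpha_e(z^e-z)+\sum_{|e\cap\{x,y\}|=1}c_e(z^e-z)+2c_{\{x,y\}}(1-z)+V(y)z,
\]
where $c_{\{x,y\}}=0$ if $x$ and $y$ are not neighbours. Treat the $\alpha_e$ as given functions of time. This is then a finite system of linear differential inequalities with nonnegative off-diagonal coefficients. The function $\psi_s^c(x,y)$ solves the corresponding equations, because the first sum vanishes for it. Both functions equal $1$ at $s=0$, so $z\le\psi^c_s$.
\end{proof}

\subsection{Proof of Proposition \ref{prop: cut}}
Let $\{c,c'\}=\{0,1\}$, in either order. It suffices to prove that $\log P_{c'}\le\log P_c+o(\sqrt t)$.

For a field $h$ on the segment, let $\pi_{s,h}^c$ be the probability measure proportional to $\nu_\rho(\eta)R_s^c(\eta)e^{h\cdot\eta}$. By the Trotter product formula, it is a limit of measures obtained from $\nu_\rho$ by random exchanges and exponential reweightings. It is therefore strongly Rayleigh, by Theorem \ref{thm: SR}.

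We choose a time dependent field by solving, backwards from $h_t=0$, the equation
\begin{equation}
\label{eq: ODE}
-\partial_sh_s(x)=\sum_y\left[(1-m_y)\left(e^{h_s(y)-h_s(x)}-1\right)+m_y\left(1-e^{h_s(x)-h_s(y)}\right)\right]-V(x).
\end{equation}
The sum is over ordinary bonds $\{x,y\}$, and $m_y\in[0,1]$ is the mean of $\eta(y)$ under $\pi^c_{s,h_s}$. This is a smooth system of ordinary differential equations, and it commutes with the reflection. So the solution is reflection symmetric, and in particular $h_s(0)=h_s(1)$.

\emph{Estimates on the field.} Let $g_s=e^{h_{t-s}}$, and let $\Delta$ be the generator of the walk on ordinary bonds. The bracket in \eqref{eq: ODE} lies between $1-g(x)/g(y)$ and $g(y)/g(x)-1$. It follows that
\begin{equation}
\label{eq: sub}
\partial_sg\le\Delta g,\qquad \partial_s(1/g)\le(\Delta+V)(1/g).
\end{equation}
By comparison and Lemma \ref{lem: walks}, $1\le1/g\le C$. In particular, the solution exists on all of $[0,t]$.

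By \eqref{eq: sub}, the ratio $g_s(x)/g_s(y)$ is a subsolution of the equation for $\psi^0$. It equals $1$ on the diagonal and at $s=0$, so it is at most $\psi_s^0(x,y)$. Hence
\begin{equation}
\label{eq: h gradient}
e^{|h_s(x)-h_s(y)|}\le1+\varepsilon_t\qquad\text{for every ordinary bond }\{x,y\}.
\end{equation}

For an ordinary bond $e=\{x,y\}$, let $\beta_e(s)=2\cosh(h_s(x)-h_s(y))-2\ge0$. Put $w=1/g-1\ge0$. Then
\[
\beta_e(t-s)=g_s(x)g_s(y)(w_s(x)-w_s(y))^2\le(w_s(x)-w_s(y))^2.
\]
Multiplying the second inequality in \eqref{eq: sub} by $w$ and summing by parts gives
\[
\frac12\partial_s\sum_xw(x)^2+\sum_{\{x,y\}\text{ ordinary}}(w(x)-w(y))^2\le\sum_xV(x)w(x)(1+w(x))\le C\Gamma.
\]
Since $w_0=0$, we conclude that
\begin{equation}
\label{eq: energy}
\int_0^t\sum_e\beta_e(s)\,ds\le C\sqrt t.
\end{equation}

\emph{Interpolation.} For $a\in\{c,c'\}$, let
\[
\Phi^a(s)=\log\sum_\eta\nu_\rho(\eta)R_s^a(\eta)e^{h_s\cdot\eta}.
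\]
Then $\Phi^c(0)=\Phi^{c'}(0)$ and $\Phi^a(t)=\log P_a$. Both dynamics are reversible for $\nu_\rho$, so $\partial_s\Phi^a$ is the mean under $\pi^a_{s,h_s}$ of
\[
U(\eta)=(\partial_sh_s-V)\cdot\eta+\sum_{(x,y)}\eta(x)(1-\eta(y))\left(e^{h_s(y)-h_s(x)}-1\right).
\]
The sum is over both orientations of each ordinary bond. The central bond contributes nothing because $h_s(0)=h_s(1)$, so $U$ is the same for both systems.

View $U$ as a quadratic polynomial in $\eta$. Equation \eqref{eq: ODE} says precisely that its gradient vanishes at $\eta=m$. Hence
\[
U(\eta)=U(m)-\sum_e\beta_e\xi_e(\eta),\qquad \xi_{\{x,y\}}(\eta)=(\eta(x)-m_x)(\eta(y)-m_y).
\]
The mean of $\xi_e$ under $\pi^c_{s,h_s}$ is a covariance, so it is nonpositive by Theorem \ref{thm: SR}. Writing $\E'$ for expectation under $\pi^{c'}_{s,h_s}$, we obtain
\begin{equation}
\label{eq: difference}
\log P_{c'}-\log P_c\le-\int_0^t\sum_e\beta_e(s)\E'\xi_e\,ds.
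\end{equation}

\emph{Local exchangeability.} Fix an integer $d\ge2$. For large $t$, each ordinary bond $e=\{x,y\}$ lies in a block $S$ of $d$ consecutive sites on one side of the central bond. By Lemmas \ref{lem: walks} and \ref{lem: gradient} and by \eqref{eq: h gradient}, an exchange across an ordinary bond changes probabilities under $\pi^c_{s,h_s}$ or $\pi^{c'}_{s,h_s}$ by a factor of at most $(1+\varepsilon_t)^2$. A permutation of $S$ is a product of at most $d^2$ such exchanges. So it changes probabilities by a factor $1+o(1)$, uniformly in $s$, $e$, and $L$. It follows that $m_y=m_x+o(1)$, and that
\[
\E'\xi_e=\frac1{d(d-1)}\sum_{\substack{i,j\in S\\i\ne j}}\E'\left[(\eta(i)-m_x)(\eta(j)-m_x)\right]+o(1)\ge-\frac1{d-1}+o(1).
\]
The inequality holds because adding the $d$ diagonal terms, each at most $1$, completes a square.

By \eqref{eq: energy} and \eqref{eq: difference},
\[
\log P_{c'}-\log P_c\le C\sqrt t\left(\frac1{d-1}+o(1)\right),
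\]
where $C$ does not depend on $d$. Since $d$ is arbitrary, the proposition follows. \qed

\subsection{Proof of Theorem \ref{thm: occ}}
For the SSEP on $\Z$, let
\[
\overline A_t=\frac1{2t}\int_0^t(\eta_s(0)+\eta_s(1))\,ds.
\]
By the graphical construction, $P_1\to\E e^{-2\gamma\sqrt t\,\overline A_t}$ as $L\to\infty$. Likewise $P_0\to Z_t(-\rho)^2$, by \eqref{eq: killing}. Propositions \ref{prop: Z} and \ref{prop: cut} thus give the limit of $t^{-1/2}\log\E e^{\theta\sqrt t\,\overline A_t}$ for $\theta<0$. Exchanging particles and holes gives it for $\theta>0$. The limit is
\begin{equation}
\label{eq: Lambda}
\Lambda(\theta)=\begin{cases}2\mu_{|\theta|/2}(-\rho)&\text{if }\theta<0,\\0&\text{if }\theta=0,\\\theta+2\mu_{\theta/2}(\rho-1)&\text{if }\theta>0.\end{cases}
\end{equation}
It is finite and convex, and hence continuous.

Next we replace $\overline A_t$ by $A_t$. Let $S_{01}$ be the exchange across the central bond, and let $a\in\R$. The self-adjoint operator $S_{01}-1+a(\eta(0)-\eta(1))$ on $L^2(\nu_\rho)$ splits into zero blocks and blocks
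\[
\begin{pmatrix}a-1&1\\1&-a-1\end{pmatrix}.
\]
It is therefore at most $\sqrt{1+a^2}-1\le a^2/2$. The other bonds contribute nonpositive operators, so the Feynman--Kac formula gives
\[
\log\E\exp\left(a\int_0^t(\eta_s(0)-\eta_s(1))\,ds\right)\le\frac{a^2t}2.
\]
Thus every exponential moment of $\sqrt t(A_t-\overline A_t)$ is bounded in $t$. By H\"older's inequality, for each $p>1$, all limit points of $t^{-1/2}\log\E e^{\theta\sqrt tA_t}$ lie between $p\Lambda(\theta/p)$ and $\Lambda(p\theta)/p$. Letting $p\downarrow1$ shows that the limit is $\Lambda(\theta)$.

In both nontrivial cases of \eqref{eq: Lambda}, we have $\Omega=-4\chi$ and $\gamma=|\theta|/2$. Using
\[
1+\frac{\Omega e^{-\sigma k^2}}{1+k^2/\gamma^2}=\frac{1+\gamma^2(1+\Omega e^{-\sigma k^2})/k^2}{1+\gamma^2/k^2},\qquad\int_0^\infty\log\left(1+\frac{\gamma^2}{k^2}\right)dk=\pi\gamma,
\]
we find that $\Lambda=\Lambda_\rho$.

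Finally, we check differentiability. For $\theta\ne0$, we may differentiate under the integral in the formula for $\Lambda_\rho$, and $\kappa_\sigma$ is smooth by the implicit function theorem. For $\theta=0$, rescale $k$ and $\kappa$ by $\gamma$ in \eqref{eq: mu}. As $\gamma\to0$, dominated convergence gives
\[
\frac{\mu_\gamma(\omega)}\gamma\to\frac{|1+2\omega|-1}2-I_{\omega<-1/2}\,|1+2\omega|=\omega.
\]
By \eqref{eq: Lambda}, both one sided derivatives of $\Lambda_\rho$ at $0$ equal $\rho$. So $\Lambda_\rho$ is finite and differentiable on $\R$, and the G\"artner--Ellis theorem gives the large deviation principle. \qed

\begin{thebibliography}{99}

\bibitem{A85} R.~Arratia. Symmetric exclusion processes: a comparison inequality and a large deviation result. \emph{Ann. Probab.} 13, 1985.

\bibitem{BBCW18} G.~Barraquand, A.~Borodin, I.~Corwin, and M.~Wheeler. Stochastic six-vertex model in a half-quadrant and half-line open asymmetric simple exclusion process. \emph{Duke Math. J.} 167, 2018.

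\bibitem{BFK23} R.~Behrend, I.~Fischer, and C.~Koutschan. Diagonally symmetric alternating sign matrices. arXiv:2309.08446.

\bibitem{BBL09} J.~Borcea, P.~Br\"and\'en, and T.~Liggett. Negative dependence and the geometry of polynomials. \emph{J. Amer. Math. Soc.} 22, 2009.

\bibitem{CLL04} C.-C.~Chang, C.~Landim, and T.-Y.~Lee. Occupation time large deviations of two-dimensional symmetric simple exclusion process. \emph{Ann. Probab.} 32, 2004.

\bibitem{CG84} J.~T.~Cox and D.~Griffeath. Large deviations for Poisson systems of independent random walks. \emph{Z. Wahrsch. Verw. Gebiete} 66, 1984.

\bibitem{DZ26} D.~Dauvergne and L.~Zhang. The directed landscape in half-space. arXiv:2604.10020.

\bibitem{DZ98} A.~Dembo and O.~Zeitouni. \emph{Large Deviations Techniques and Applications}. Second edition, Springer, 1998.

\bibitem{DDR04} B.~Derrida, B.~Dou\c cot, and P.-E.~Roche. Current fluctuations in the one-dimensional symmetric exclusion process with open boundaries. \emph{J. Stat. Phys.} 115, 2004.

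\bibitem{DG09} B.~Derrida and A.~Gerschenfeld. Current fluctuations of the one dimensional symmetric simple exclusion process with step initial condition. \emph{J. Stat. Phys.} 136, 2009.

\bibitem{GQ24} F.~Gao and J.~Quastel. Deviation inequalities and moderate deviations for the symmetric exclusion process. \emph{Electron. J. Probab.} 29, 2024.

\bibitem{GGMW23} A.~Garbali, J.~de~Gier, W.~Mead, and M.~Wheeler. Symmetric functions from the six-vertex model in half-space. arXiv:2312.14348.

\bibitem{GMMSB24} A.~Grabsch, H.~Moriya, K.~Mallick, T.~Sasamoto, and O.~B\'enichou. Semi-infinite simple exclusion process: from current fluctuations to target survival. \emph{Phys. Rev. Lett.} 133, 2024.

\bibitem{H23} J.~He. Boundary current fluctuations for the half space ASEP and six vertex model. arXiv:2303.16335.

\bibitem{IMS21} T.~Imamura, K.~Mallick, and T.~Sasamoto. Distribution of a tagged particle position in the one-dimensional symmetric simple exclusion process with two-sided Bernoulli initial condition. \emph{Comm. Math. Phys.} 384, 2021.

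\bibitem{IL90} H.~Ishii and P.-L.~Lions. Viscosity solutions of fully nonlinear second-order elliptic partial differential equations. \emph{J. Differential Equations} 83, 1990.

\bibitem{K87} C.~Kipnis. Fluctuations des temps d'occupation d'un site dans l'exclusion simple sym\'etrique. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 23, 1987.

\bibitem{KOV89} C.~Kipnis, S.~Olla, and S.~R.~S.~Varadhan. Hydrodynamics and large deviation for simple exclusion processes. \emph{Comm. Pure Appl. Math.} 42, 1989.

\bibitem{K02} G.~Kuperberg. Symmetry classes of alternating-sign matrices under one roof. \emph{Ann. of Math.} 156, 2002.

\bibitem{L92} C.~Landim. Occupation time large deviations for the symmetric simple exclusion process. \emph{Ann. Probab.} 20, 1992.

\bibitem{L09} T.~Liggett. Distributional limits for the symmetric exclusion process. \emph{Stochastic Process. Appl.} 119, 2009.

\bibitem{MVK14} B.~Meerson, A.~Vilenkin, and P.~L.~Krapivsky. Survival of a static target in a gas of diffusing particles with exclusion. \emph{Phys. Rev. E} 90, 2014.

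\bibitem{SS23} S.~Saha and T.~Sadhu. Current fluctuations in a semi-infinite line. \emph{J. Stat. Mech.}, 2023.

\bibitem{SSJS24} K.~Sharma, S.~Saha, S.~Jangid, and T.~Sadhu. Large deviations of current for the symmetric simple exclusion process on a semi-infinite line and on an infinite line with a slow bond. Preprint, 2024.

\bibitem{SM24} N.~R.~Smith and B.~Meerson. Macroscopic fluctuation theory of local time in lattice gases. \emph{Physica A} 639, 2024.

\bibitem{S17} J.-M.~St\'ephan. Return probability after a quench from a domain wall initial state in the spin-1/2 XXZ chain. \emph{J. Stat. Mech.}, 2017.

\end{thebibliography}
\end{document}
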